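\documentclass[10pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Sym}{{\rm Sym}}
\newcommand{\St}{{\rm St}}
\newcommand{\Sol}{{\rm Sol}}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\Pol}{{\rm Pol}(0)}
\newcommand{\Gb}{\Gamma}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title{\textbf{Branching and the conjugacy problem in self-replicating groups of bounded automata}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a self-replicating group generated by a bounded automaton is either virtually cyclic or weakly regular
branch, and that in the second case all its proper quotients are virtually nilpotent. We deduce that the (simultaneous)
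conjugacy problem is decidable in all these groups, by a single algorithm which takes the automaton as part of its
input. In particular, the conjugacy problem is decidable in the iterated monodromy group of every post-critically finite
polynomial.\\

\noindent \textbf{Mathematics Subject Classification 2020}: 20E08, 20F10, 37F20\\

\noindent \textbf{Keywords}: automorphism of a rooted tree, conjugacy problem, bounded automaton, weakly branch group,
iterated monodromy group
\end{abstract}

\section{Introduction}

A finite invertible automaton over an alphabet $X$ generates a group of automorphisms of the rooted tree $T$ with vertex
set $X^*$. Such groups have supplied examples of infinite torsion groups, groups of intermediate growth and new amenable
groups, and they encode the dynamics of expanding maps (see \cite{gns,branch,nek} and the references therein).

An automorphism $g$ of $T$ induces an automorphism $g|_v$ on the subtree below each vertex $v$, called its
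\textit{state} at $v$. It is \textit{bounded} if it has finitely many states and the number of vertices $v\in X^n$ with
$g|_v\neq e$ is bounded independently of $n$. The bounded automorphisms form the group $\Pol$ introduced by
S.~Sidki~\cite{sidki}. A group \textit{generated by a bounded automaton} is a finitely generated subgroup of $\Pol$ which
contains all states of its elements. Such a group $G$ is \textit{self-replicating} if it is transitive on $X$ and, for
each $x\in X$, every element of $G$ is the state at $x$ of an element of $G$ that fixes $x$. The Grigorchuk group, the
Gupta--Sidki groups, the Basilica and BSV groups, the Hanoi Towers group on three pegs, and the iterated monodromy groups
of post-critically finite polynomials are all self-replicating groups generated by bounded automata.

Most of what is known about the algebra of the individual groups on this list rests on branching. A self-replicating
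group $G$ is \textit{weakly regular branch over} a non-trivial normal subgroup $K$ if $K$ contains the product of the
copies of $K$ acting on the subtrees of the first level. It is \textit{regular branch} if in addition $K$ has finite
index. So far this property has been established by finding suitable commutators, separately for each group or family of
groups.

The conjugacy problem has been treated in the same way. It was solved for the Grigorchuk group in \cite{leonov,rozhkov},
for certain classes of branch groups in \cite{wil-zal,grig-wil}, and for the Basilica and BSV groups in \cite{gz2}.
I.~Bondarenko, N.~Bondarenko, S.~Sidki and F.~Zapata \cite{bbsz} solved the conjugacy problem in the whole group $\Pol$.
As noted in \cite{kms}, this does not solve it in subgroups of $\Pol$, because a bounded conjugator need not belong to the
subgroup. For groups generated by arbitrary finite automata both the conjugacy problem \cite{sv} and the order problem
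\cite{gillibert,bm} are undecidable. Further algorithms for bounded automata, concerning finiteness and orbits, are given
in \cite{bw,bartholdi}.

In this paper we settle both questions for all self-replicating groups generated by bounded automata. The first result is
that these groups branch unless they are virtually cyclic.

\begin{theorem}\label{thm_structure}
Let $G$ be a self-replicating group generated by a bounded automaton. If $G$ is not virtually cyclic, then
\begin{enumerate}
\item $G$ is weakly regular branch;
\item every proper quotient of $G$ is virtually nilpotent.
\end{enumerate}
\end{theorem}

For the Basilica group the second statement is due to D.~Francoeur \cite{francoeur}. That group maps onto the Heisenberg
group, so ``virtually nilpotent'' cannot be improved to ``virtually abelian''. Since finitely generated virtually
nilpotent torsion groups are finite, we see that the structure of the Grigorchuk and Gupta--Sidki groups is forced.

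\begin{corollary}
Every self-replicating torsion group generated by a bounded automaton is a just-infinite regular branch group.
\end{corollary}

Theorem~\ref{thm_structure} allows us to carry out a recursive search for conjugators inside a virtually nilpotent
group, where ascending chains of subgroups terminate.

\begin{theorem}\label{thm_conjugacy}
There is an algorithm which, given a bounded automaton generating a self-replicating group $G$ and bounded automorphisms
$a_1,\ldots,a_k,b_1,\ldots,b_k$, decides whether there exists $g\in G$ with $g^{-1}a_ig=b_i$ for all $i$. In particular,
the (simultaneous) conjugacy problem is decidable in every self-replicating group generated by a bounded automaton.
\end{theorem}

The iterated monodromy group of a post-critically finite polynomial is self-replicating and, in a suitable basis,
generated by a bounded automaton \cite[Chapters 5 and 6]{nek}. Hence we obtain the following.

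\begin{corollary}
The iterated monodromy group of every post-critically finite polynomial has decidable conjugacy problem. It is either
virtually cyclic, as for $z^d$ and the Chebyshev polynomials, or weakly regular branch with all proper quotients
virtually nilpotent.
\end{corollary}

We prove Theorem~\ref{thm_structure} in Section~\ref{Section_Structure}. The starting point is the well-known fact that
the Schreier graphs of $G$ contain arbitrarily large finite sets with boundary of bounded size. We derive from it a
dichotomy: if a subgroup has a normalizer of finite index, then at each deep vertex its states form either the trivial
group or a subgroup of finite index in $G$. The remaining obstacle to branching is that the action on one subtree may
determine the action on a part of another. We rule this out by an isoperimetric argument of the type used by Coulhon and
Saloff-Coste \cite{csc}. This step is analogous to Moss\'e's recognizability theorem for substitutions \cite{mosse}. The
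commutator argument which produces nilpotent quotients is familiar from subdirect products (see \cite{bhms}).

Theorem~\ref{thm_conjugacy} is proved in Section~\ref{Section_Conjugacy}. Computing conjugators modulo a branching
subgroup is the idea of \cite{leonov,rozhkov,grig-wil}, and the finiteness of our recursion is a version for tuples of the
finiteness of orbit-signalizers in \cite{bbsz}. The last section contains examples. They show that
Theorem~\ref{thm_structure} fails without either of its two hypotheses on the action. We do not settle the conjugacy
problem for groups of bounded automata that are not self-replicating.

\section{Preliminaries}

Let $d=|X|\geq 2$. Actions are on the right, so that $(vw)^g=v^gw^{g|_v}$ and $(gh)|_v=g|_v\,h|_{v^g}$. We write
$g=(g|_x)_{x\in X}\,\pi_g$ with $\pi_g\in\Sym(X)$. The boundary $X^\omega$ of the tree carries the uniform measure, and
$\xi_n$ is the prefix of length $n$ of $\xi\in X^\omega$. By $v*g$ we denote the automorphism which acts as $g$ on the
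subtree below $v$ and trivially elsewhere, and $K^X$ is the product of the groups $x*K$, $x\in X$. Finite groups are
counted among the virtually cyclic groups.

Throughout Sections~\ref{Section_Structure} and~\ref{Section_Conjugacy}, $G$ is a self-replicating group generated by a
bounded automaton. It is transitive on every level. Hence it is infinite, its orbits in $X^\omega$ are dense, and the
closure in $\Aut(T)$ of any subgroup of finite index has open orbits in $X^\omega$.

The group $G$ is contracting \cite{bn}. Thus it has a finite generating set $S=S^{-1}\ni e$, closed under taking states,
such that for some $j_0$
\begin{equation}\label{eqn_contraction}
(st)|_v\in S\quad\mbox{ for all } s,t\in S \mbox{ and } v\in X^{j_0}.
\end{equation}
It follows that for every $g\in G$ we have $g|_v\in S$ for all sufficiently long $v$. We fix such a set $S$ and an integer
$C\geq 1$ such that, for every $n$, at most $C/2$ pairs $(v,s)\in X^n\times S$ satisfy $s|_v\neq e$.

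Let $G_v$ be the stabilizer of a vertex $v$, and let $\St(n)$ be the pointwise stabilizer of $X^n$ in $G$. The map
$g\mapsto g|_v$ is a homomorphism of $G_v$ onto $G$, whose kernel we denote by $N_v$. For $M\leq G$ and
$\xi\in X^\omega$ put
\[
M|_v=\{g|_v \mid g\in M\cap G_v\},\qquad N_\xi=\bigcup_{n\geq 0} N_{\xi_n}.
\]
We have $(M|_v)|_w=M|_{vw}$ and
\begin{equation}\label{eqn_kernels}
N_v^g=N_{v^g},\qquad N_v\leq N_{vw},\qquad N_{vw}|_v=N_w,\qquad \bigcap_{x\in X}N_{vx}\leq N_v .
\end{equation}

We will use the following known results.
\begin{enumerate}
\item[(F1)] If a group is not virtually cyclic, then for every finite generating set and every $r\geq1$ the sphere of
radius $r$ has more than $r$ elements \cite{wvdd}.
\item[(F2)] A finite conjugation-invariant set of elements of finite order generates a finite subgroup (Dicman's lemma,
see \cite{robinson}).
\item[(F3)] A finitely generated group that satisfies all laws of some finite group is finite (see \cite{neumann}).
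\item[(F4)] Given a finite presentation of a polycyclic-by-finite group, one can decide membership in finitely generated
subgroups, find their presentations, and find generators of the intersection of two of them \cite{bcrs}. The product of two
subgroups is closed in the profinite topology \cite{lw}. Hence one can also decide whether two cosets meet and compute
their intersection.
\end{enumerate}

\section{The structure of self-replicating groups of bounded automata}\label{Section_Structure}

\textbf{Tiles.} The group $G$ acts on $X^n\times G$ by the rule $(v,h)^g=(v^g,h\,g|_v)$. This action is transitive and the
stabilizer of $(u,e)$ is $N_u$. So we may identify $X^n\times G$ with the coset space $N_u\backslash G$ for any
$u\in X^n$. We call the sets $X^n\times\{h\}$ \textit{tiles}.

For a finitely supported function $f$ from a $G$-set $\Omega$ to the non-negative integers, put
\[
|\nabla f|=\sum_{\omega\in\Omega}\sum_{s\in S}|f(\omega^s)-f(\omega)|.
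\]
The indicator function of a tile has $|\nabla f|\leq C$. Pushing $f$ forward along a $G$-map, that is, summing it over the
fibers, does not increase $|\nabla f|$. Pulling it back along a $k$-to-one $G$-map multiplies $|\nabla f|$ by $k$. If
$\Omega$ is infinite and transitive, then $\max f\leq|\nabla f|$, because a point where $f$ is maximal can be joined to a
point where it vanishes.

\begin{lemma}\label{lemma_degree}
Let $L\leq G$ have infinite index, let $\xi\in X^\omega$, and suppose that $k=[N_\xi:L\cap N_\xi]$ is finite. Then
$[L:L\cap N_\xi]\leq kC|S|$.
\end{lemma}
\begin{proof}
Let $h_1,\ldots,h_t\in L$ lie in different right cosets of $L\cap N_\xi$. Choose a prefix $u=\xi_n$ such that
$h_i|_u\in S$ for all $i$. The $G$-set $\Omega=(L\cap N_u)\backslash G$ maps onto $N_u\backslash G=X^n\times G$ with
fibers of size at most $k$. Let $f$ be the indicator function of the preimage of $X^n\times S$, so that
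$|\nabla f|\leq kC|S|$. The $t$ points $(L\cap N_u)h_i$ are distinct and lie in the support of $f$. They all have the same
image in the infinite set $L\backslash G$. Pushing $f$ forward to $L\backslash G$ gives $t\leq kC|S|$.
\end{proof}

\begin{lemma}\label{lemma_isoperimetry}
Let $H\leq G$ have finite index, and let $M$ be a normal subgroup of $H$ containing $N_u$ for some $u\in X^n$. If $H/M$ is
not virtually cyclic, then $d^n\leq 16C^2[G:H]$.
\end{lemma}
\begin{proof}
Push the indicator function of a tile forward to $M\backslash G$. We get a function $f$ with sum $d^n$ and
$|\nabla f|\leq C$. Put $Q=H/M$. For $g\in G$ define $f_g$ on $Q$ by $f_g(q)=f(qg)$, and choose $g$ so that the sum $t$ of
$f_g$ is at least $d^n/[G:H]$.

By Schreier's lemma, $H$ is generated by finitely many elements $gwg^{-1}$, where each word $w$ labels a closed path at
$Hg$ in the Schreier graph of $H\backslash G$ which passes no edge more than twice. If $y\in Q$ is the image of such a
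generator, then $f_g(qy)=f(qgw)$. Following the path letter by letter, we get
\[
\sum_{q\in Q}|f_g(qy)-f_g(q)|\leq 2C .
\]
Let $r=\lfloor t/2C\rfloor$. For every $y$ in the ball of radius $r$ in $Q$ the left-hand side is at most $t$, and so
$\sum_q\min(f_g(q),f_g(qy))\geq t/2$. Since $f_g$ takes non-negative integer values, the sum of the last expression over
all $y\in Q$ is at most $t^2$. Hence the ball has at most $2t<4C(r+1)$ elements. By (F1) it has at least $(r+1)(r+2)/2$
elements. Therefore $r+2<8C$ and $t<2C(r+1)<16C^2$.
\end{proof}

\subsection{Almost normal subgroups}

We call a subgroup of $G$ \textit{almost normal} if its normalizer has finite index. The subgroups $N_v$ are almost
normal. If $M$ is almost normal, then so is $M|_v$.

\begin{lemma}\label{lemma_dichotomy}
Let $M$ be almost normal and $\xi\in X^\omega$. Then either $M|_{\xi_n}$ has finite index in $G$ for all large $n$, or
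$M|_{\xi_n}$ is trivial for all large $n$.
\end{lemma}
\begin{proof}
Both properties pass from a vertex to its descendants, so it suffices to find one suitable prefix of $\xi$. Let $H$ be the
normalizer of $M$, and consider the subgroup $L=M(H\cap N_\xi)$.

Suppose that $L$ has finite index. Then it is finitely generated, so $L=M(H\cap N_u)$ for some prefix $u$ of $\xi$. Hence
$L\cap G_u=(M\cap G_u)(H\cap N_u)$, and $M|_u=L|_u$ has finite index in $G$.

Suppose that $L$ has infinite index. By Lemma~\ref{lemma_degree} the subgroup $L\cap N_\xi$ has finite index in $L$. So the
orbit $\xi^M$ is finite, say of size $t$. The closure $\overline H$ normalizes $\overline M$, and therefore every point of
the open set $\xi^{\overline H}$ has an $M$-orbit of size $t$. Choose a prefix $u$ of $\xi$ with
$uX^\omega\subset\xi^{\overline H}$ and $|u^M|=t$. For every $\zeta\in uX^\omega$ the natural map $\zeta^M\to u^M$ is a
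bijection, so $M\cap G_u$ fixes $\zeta$. Thus $M|_u$ is trivial.
\end{proof}

We say that $M$ is \textit{large at} $\xi$ in the first case and \textit{small at} $\xi$ in the second. The following
remarks are immediate and will be used without reference.
\begin{itemize}
\item $M$ is small at $\xi$ if and only if $\xi^M$ is finite. If $M$ is large at $\xi$, then $\xi^{\overline M}$ is open.
\item $M$ is small at $v\xi$ if and only if $M|_v$ is small at $\xi$.
\item The set of points at which $M$ is small is open and closed. If $M$ is small at every point of an $M$-invariant closed
set, then by compactness $M$ induces a finite group on this set.
\item Since the orbits of $G$ are dense, a normal subgroup is either finite or large at every point.
\end{itemize}

From now until the end of Section~\ref{Section_Structure} \textit{we assume that $G$ is not virtually cyclic}. Let $P$ be
the normal subgroup generated by all the $N_v$.

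\begin{lemma}\label{lemma_intersection}
The group $P$ is infinite. If two almost normal subgroups are large at $\xi$, then so is their intersection. If two normal
subgroups are infinite, then so is their mutual commutator subgroup.
\end{lemma}
\begin{proof}
Lemma~\ref{lemma_isoperimetry} with $H=G$ and $M=1$ shows that some $N_w$ is non-trivial. Since $N_{vw}/N_v\cong N_w$, the
orders of the groups $N_v$ have no finite bound. Hence $P$ is infinite. It also follows that $G$ is not virtually abelian.
Otherwise $G_v/N_v\cong G$ would force every $N_v$ to be finite, and the finite subgroups of $G$ would have bounded order.

Let $M_1,M_2$ be large at $\xi$. Passing to subgroups of finite index, which is unnecessary if they are normal, we may
assume that they normalize each other. For every long prefix $u$ of $\xi$ the group $H=M_1|_u\cap M_2|_u$ has finite index
in $G$, and $[M_1,M_2]|_u\geq[H,H]\neq1$. So $[M_1,M_2]$, which lies in $M_1\cap M_2$, is large at $\xi$.
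\end{proof}

\begin{proposition}\label{prop_quotients}
Let $M$ be an infinite normal subgroup of $G$. Then $G/M$ is virtually nilpotent, and $M|_v\geq P$ for all sufficiently
long $v$.
\end{proposition}
\begin{proof}
The subgroup $M$ is large at every point, so there is $n$ such that $M|_v$ has finite index for all $v\in X^n$. For these
$v$ the subgroup $MN_v$ has finite index. The subgroups $N_v\cap\St(n)$, $v\in X^n$, are normal in $\St(n)$ and have
trivial intersection. Hence every iterated commutator with one entry from each of them is trivial. Their images in $G/M$
have finite index, and the intersection of these images is therefore a nilpotent subgroup of finite index.

The index $[G:MN_v]$ depends only on $|v|$ and does not increase with $|v|$. So for long $v$ and every $w$ we have
$MN_{vw}=MN_v$. Then $N_{vw}\leq(M\cap G_v)N_v$, and taking states at $v$ gives $N_w\leq M|_v$.
\end{proof}

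For an infinite normal subgroup $M$ let $\delta(M)$ be the least $n$ such that $M|_v\geq P$ whenever $|v|\geq n$. Put
$c=\delta([P,P])$, so that $\delta(P)\leq c$. If $|v|\geq\max(\delta(M),c)$, then $[M,P]|_v\geq[P,P]$. Hence
\begin{equation}\label{eqn_delta}
\delta([M,P])\leq\max(\delta(M),c)+c .
\end{equation}

\subsection{Linked points}

The next definition records which subtrees control the action of $G$ near a given point. For $\xi\in X^\omega$ put
\[
B_n(\xi)=\{u\in X^n\mid N_u\mbox{ is small at }\xi\},\qquad
B(\xi)=\{\eta\in X^\omega\mid \eta_n\in B_n(\xi)\mbox{ for all }n\}.
\]
We say that the points of $B(\xi)$ are \textit{linked} with $\xi$. Clearly $\xi\in B(\xi)$. The function $B_n$ is locally
constant and $B_n(\xi^g)=B_n(\xi)^g$. Therefore $G$ permutes the values of $B_n$ transitively, and $|B_n(\xi)|$ does not
depend on $\xi$. Put $m=|B_1(\xi)|$.

\begin{lemma}\label{lemma_linked}
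\begin{enumerate}
\item $B_n(\xi)$ is the set of prefixes of length $n$ of the points of $B(\xi)$.
\item The sets $B(\xi)$ form a $G$-invariant partition of $X^\omega$ into closed \emph{classes}.
\item $v\eta\in B(v\xi)$ if and only if $\eta\in B(\xi)$. Consequently $|B_n(\xi)|=m^n$.
\item $N_u$ preserves every class that meets $uX^\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{eqn_kernels}), prefixes of words in $B_n(\xi)$ have the same property. If $N_{ux}$ is large at $\xi$ for every
$x\in X$, then so is $N_u$, by (\ref{eqn_kernels}) and Lemma~\ref{lemma_intersection}. Hence every word in $B_n(\xi)$
extends to a word in $B_{n+1}(\xi)$. This proves the first statement.

Let $\eta\in B(\xi)$ and $u\in B_n(\eta)$. For large $j$ a subgroup of finite index in $N_u$ lies in $N_{\eta_j}$, and the
$N_{\eta_j}$-orbit of $\xi$ is finite. So $u\in B_n(\xi)$. The sets $B_n(\eta)\subset B_n(\xi)$ have the same size, hence
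they are equal, and $B(\eta)=B(\xi)$. This proves the second statement.

The equivalence in the third statement follows from $N_{vu}|_v=N_u$. It shows that the part of a class below any of its
prefixes is a shifted class, which gives the formula for $|B_n(\xi)|$. Finally, $N_u$ fixes a point in every class that
meets $uX^\omega$.
\end{proof}

We shall prove that $m=1$. For this we first construct a branching subgroup for the action on the set of classes.

\vspace{0.2cm}\textbf{Rigid stabilizers of classes.} Let $D_v$ be the group of those $g\in G_v$ which preserve every class
disjoint from $vX^\omega$. It is normal in $G_v$, and $D_v^g=D_{v^g}$. So $R_n=D_v|_v$ is a normal subgroup of $G$ which
depends only on $n=|v|$. We claim that
\begin{equation}\label{eqn_compose}
g\in D_v\ \mbox{ and }\ g|_v\in D_w\quad\Longrightarrow\quad g\in D_{vw}.
\end{equation}
Indeed, take a class disjoint from $vwX^\omega$. If it is disjoint from $vX^\omega$, then $g$ preserves it. Otherwise it is
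of the form $B(v\xi)$, where $B(\xi)$ is disjoint from $wX^\omega$. Then $\xi^{g|_v}\in B(\xi)$, and so
$(v\xi)^g\in B(v\xi)$.

Every $R_n$ is infinite. To see this, take $v\in X^n$. The union of the classes disjoint from $vX^\omega$ is the open and
closed set $\{\xi\mid v\notin B_n(\xi)\}$. Write it as a finite union of cylinders $w_iX^\omega$. A class that meets
$vX^\omega$ meets none of these cylinders, so each $N_{w_i}$ is large at every point of $vX^\omega$. By
Lemma~\ref{lemma_intersection} the same is true of $G_v\cap\bigcap_iN_{w_i}$, and this subgroup lies in $D_v$.

\begin{lemma}\label{lemma_branching}
There exist an infinite normal subgroup $K_0$ of $G$ and $\ell\geq1$ such that $K_0\leq R_n$ for every multiple $n$ of
$\ell$.
\end{lemma}
\begin{proof}
Put $j=c+1$ and $n_0=\max(\delta(R_j),1)$. We first show that
\begin{equation}\label{eqn_gain}
[R_n,P]\leq R_{n+j}\qquad\mbox{ for all } n\geq n_0.
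\end{equation}
Let $w\in X^n$, $g\in D_w$ and $p\in P$. Choose $r\in R_j\cap G_w$ with $r|_w=p$. Then $[g,r]\in R_j\cap D_w$. For
$v\in X^j$ there is $h\in D_v$ with $h|_v=[g,r]$. By (\ref{eqn_compose}) we have $h\in D_{vw}$, and $h|_{vw}=[g|_w,p]$.
This proves (\ref{eqn_gain}).

Define $L_0=R_{n_0}$ and $L_{i+1}=[L_i,P]$. These are infinite normal subgroups, and by (\ref{eqn_gain}) and
(\ref{eqn_delta})
\[
L_i\leq R_{n_0+ij},\qquad \delta(L_i)\leq\max(\delta(L_0),c)+ic .
\]
Since $j>c$, we can choose $i$ with $\delta(L_{i+1})\leq n_0+ij$. Put $\ell=n_0+ij$ and $K_0=L_{i+1}$.

Let $v\in X^\ell$, $l\in L_i$ and $p\in P$. There are $g\in D_v$ with $g|_v=l$ and $r\in K_0\cap G_v$ with $r|_v=p$. Then
$[g,r]$ lies in $K_0\cap D_v$ and has state $[l,p]$ at $v$. Therefore $K_0\leq(K_0\cap D_v)|_v$. By (\ref{eqn_compose}) and
induction, the same inclusion holds whenever $|v|$ is a multiple of $\ell$.
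\end{proof}

\subsection{Linked points coincide}

\begin{lemma}\label{lemma_values}
There is a constant $k$ such that, for infinitely many $n$, the function $B_n$ takes at most $k$ values on each cylinder
$uX^\omega$, $u\in X^n$.
\end{lemma}
\begin{proof}
If $m=d$, then $B_n$ is constant. Assume that $m<d$. Then every class has measure zero. A finite union of classes is thus a
proper closed set, and cannot be $G$-invariant. So the stabilizer $L$ of a class $B(\xi)$ has infinite index in $G$. It
contains $N_\xi$, and Lemma~\ref{lemma_degree} gives $|\xi^L|\leq t$, where $t=C|S|$.

Let $n+1$ be a multiple of $\ell$, and let $w\in X^{n+1}$ and $u\in X^n$. The union of the classes that meet $uX^\omega$ is
$\{\xi\mid u\in B_n(\xi)\}$. Its measure is independent of $u$, and the sum of these measures over all $u$ is $m^n$. So its
measure is $(m/d)^n$. Likewise, the classes that meet $wX^\omega$ cover a set of the smaller measure $(m/d)^{n+1}$. Hence
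there is $\xi\in uX^\omega$ whose class is disjoint from $wX^\omega$. This class is preserved by $D_w$, so
$|u^{D_w}|\leq t$. We have shown that all orbits of $D_w$ on $X^n$ have size at most $t$.

For a group $M$ let $V(M)$ be the verbal subgroup generated by the values in $M$ of the laws of $\Sym(t)$. Then
$V(D_w)\leq\St(n)$, and by Lemma~\ref{lemma_branching}
\[
\St(n)|_w\geq V(R_{n+1})\geq V(K_0).
\]
For long $v$ the group $K_0|_v$ has finite index in $G$, so it is finitely generated and infinite. By (F3) we get
$V(K_0)|_v\geq V(K_0|_v)\neq1$. Thus the normal subgroup $V(K_0)$ is large at every point, and its closure has a finite
number $k_0$ of orbits in $X^\omega$. The function $B_n$ is locally constant and invariant under $\St(n)$. Hence it takes
at most $k_0$ values on $wX^\omega$, and at most $k=dk_0$ values on $uX^\omega$.
\end{proof}

\begin{proposition}\label{prop_m_equals_1}
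Every class consists of one point.
\end{proposition}
\begin{proof}
Let $n$ and $k$ be as in Lemma~\ref{lemma_values}, and let $\mathcal B$ be the set of values of $B_n$. Every member of
$\mathcal B$ that contains $u$ is a value of $B_n$ on $uX^\omega$. Counting the pairs $u\in B\in\mathcal B$ gives
\[
|\mathcal B|\,m^n\leq k\,d^n .
\]
Fix $B\in\mathcal B$, and let $H$ be its stabilizer in $G$, so that $[G:H]=|\mathcal B|$. The set
$Y=\{\xi\mid B_n(\xi)=B\}$ is open, closed, non-empty and $H$-invariant. For $u\in B$ the group $N_u$ preserves every class
in $Y$, so $N_u\leq H$. It is small at every point of $Y$, so it induces a finite group on $Y$. The subgroup
$M=\langle N_u\mid u\in B\rangle$ is normal in $H$, and by (F2) it also induces a finite group on $Y$.

If $H/M$ were virtually cyclic, then so would be the group induced by $H$ on $Y$. So would be $H|_w$ for any cylinder
$wX^\omega\subset Y$. This is impossible, since $H|_w$ has finite index in $G$. Hence Lemma~\ref{lemma_isoperimetry}
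applies and gives $d^n\leq16C^2|\mathcal B|$. Therefore $m^n\leq16C^2k$ for infinitely many $n$, and $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_structure}]
By Proposition~\ref{prop_m_equals_1} the elements of $D_v$ act trivially outside $vX^\omega$. So
Lemma~\ref{lemma_branching} says that $v*K_0\leq G$ whenever $|v|$ is a multiple of $\ell$. Taking states, we get the same
for every $v$. Put
\[
K=\{g\in G\mid v*g\in G\mbox{ for all } v\in X^*\}.
\]
This subgroup contains $K_0$, it is normal because $G$ is self-replicating, and $K^X\leq K$. Thus $G$ is weakly regular
branch over $K$.

Let $M$ be a non-trivial normal subgroup, and let $g\in M$ move a vertex $v$. The commutators $[g,v*h]$, $h\in K$, are
pairwise distinct elements of $M$. So $M$ is infinite, and $G/M$ is virtually nilpotent by
Proposition~\ref{prop_quotients}.
\end{proof}

\section{The conjugacy problem}\label{Section_Conjugacy}

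We no longer exclude virtually cyclic groups. In all cases $G$ has a normal subgroup $K$ such that $K^X\leq K$ and
$\Gb=G/K$ is virtually nilpotent: for virtually cyclic $G$ take $K=1$. We write $\bar g$ for the image of $g$ in $\Gb$. The
map
\[
G\to\Gb\wr\Sym(X),\qquad g\mapsto(\,\overline{g|_x}\,)_{x\in X}\,\pi_g,
\]
has kernel $K^X$. Let $\Delta$ be its image and $\lambda:\Delta\to\Gb$ the natural homomorphism. Since $K^X\leq G$, we have
the following test for elements $g_x\in G$ and $\pi\in\Sym(X)$:
\begin{equation}\label{eqn_membership}
g=(g_x)_{x\in X}\,\pi\in G\iff(\bar g_x)_{x\in X}\,\pi\in\Delta,\qquad
\mbox{and then }\ \bar g=\lambda\bigl((\bar g_x)_{x\in X}\,\pi\bigr).
\end{equation}

\subsection{Computation of a branching subgroup}

\begin{lemma}\label{lemma_compute_K}
From an automaton generating $G$ one can compute a set $S$ satisfying (\ref{eqn_contraction}), a finite presentation on the
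generators $S$ of a group $\Gb=G/K$ as above, and the homomorphism $\lambda$.
\end{lemma}
\begin{proof}
Equality of finite-state automorphisms is decidable, so $S$ and $j_0$ can be found by exhaustive search. Next we search for
a finite set $\mathcal R$ of words over $S$ with the following properties.
\begin{enumerate}
\item $\mathcal R$ contains all words of length at most $3$ that are trivial in $G$, and the group
$\Gb=\langle S\mid\mathcal R\rangle$ is virtually nilpotent.
\item The assignment $(\,\overline{s|_x}\,)_{x}\,\pi_s\mapsto\bar s$, $s\in S$, extends to a homomorphism $\lambda$ from the
subgroup of $\Gb\wr\Sym(X)$ generated by these elements to $\Gb$. Here $\bar s$ is the generator $s$ of $\Gb$.
\item $x*r\in G$ for all $x\in X$ and $r\in\mathcal R$.
\end{enumerate}
Each property can be confirmed in finite time when it holds. For the first, enumerate the subgroups of finite index in
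$\Gb$ and the consequences of their relations, until all left-normed commutators of some fixed weight in the generators of
one such subgroup are seen to be trivial. For the second use (F4), and for the third enumerate the elements of $G$. A
suitable $\mathcal R$ exists, because a finitely generated virtually nilpotent group $G/K$ is finitely presented. So the
search terminates.

It remains to check that any $\mathcal R$ with these properties defines a suitable $K$. We show by induction on the length
that a word $w$ which is trivial in $G$ is trivial in $\Gb$. For $|w|\leq3$ this is the first property. Let $|w|>3$, and
compute the states of $w$ letter by letter as words over $S$. By (\ref{eqn_contraction}) and the relations of length at
most $3$, each state at level $j_0$ equals, both in $G$ and in $\Gb$, a word of length at most $\lceil|w|/2\rceil$. By
induction these states are trivial in $\Gb$. Applying the second property $j_0$ times, we conclude that $w$ is trivial in
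$\Gb$.

Thus $\Gb=G/K$, where $K$ is the normal closure of $\mathcal R$ in $G$. The third property and self-replication give
$K^X\leq G$. Then the second property gives $K^X\leq K$.
\end{proof}

\subsection{Systems of conjugacy equations}

A \textit{system} $\Sigma$ is a finite directed graph, possibly with loops and multiple edges, in which every edge is
labeled by a pair $(a,b)$ of bounded automorphisms. Let $V$ be its vertex set. A \textit{solution} is a family
$(g_p)\in G^V$ such that
\[
a\,g_q=g_p\,b\qquad\mbox{ for every edge }\ p\overset{(a,b)}{\longrightarrow}q .
\]
Theorem~\ref{thm_conjugacy} concerns the system with one vertex and loops $(a_1,b_1),\ldots,(a_k,b_k)$.

By a \textit{coset} in a group we mean a subset, possibly empty, that is closed under the operation $xy^{-1}z$. The
solutions of $\Sigma$ form a coset in $G^V$. We denote its image in $\Gb^V$ by $\Sol(\Sigma)$.

\vspace{0.2cm}\textbf{Derived systems.} Call $\tau=(\tau_p)\in\Sym(X)^V$ \textit{admissible} if
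$\pi_a\tau_q=\tau_p\pi_b$ for every edge as above. A family $(g_p)\in G^V$ is a solution if and only if
$\tau=(\pi_{g_p})$ is admissible and the states $g_p|_x$ solve the system with vertex set $V\times X$ and edges
\[
(p,x)\longrightarrow(q,x^a)\quad\mbox{ labeled by }\quad(a|_x,\ b|_{x^{\tau_p}}),
\]
one for each edge of $\Sigma$ and each $x\in X$. An edge labeled by $(e,e)$ only says that two unknowns are equal. Delete
each such edge and identify its ends, and then delete the isolated vertices. We call the result the \textit{derived system}
$\Sigma_\tau$.

\begin{lemma}\label{lemma_finite_family}
Up to isomorphism, only finitely many systems can be obtained from $\Sigma$ by repeatedly passing to derived systems.
\end{lemma}
\begin{proof}
After $n\geq1$ steps, each edge descends from an edge $(a,b)$ of $\Sigma$ and has a label $(a|_v,b|_w)\neq(e,e)$ with
$v,w\in X^n$. Different descendants of the same edge have different $v$ and different $w$. Since $a$ and $b$ are bounded,
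the number of edges is bounded independently of $n$. There are no isolated vertices, and the labels belong to a finite set.
\end{proof}

So we can compute a finite family $\mathcal F$ of systems which contains the given one and is closed under derivation.

\vspace{0.2cm}\textbf{Solutions modulo $K$.} Let $\Sigma\in\mathcal F$, let $\tau$ be admissible, and let $V_\tau$ be the
vertex set of $\Sigma_\tau$. For a coset $Z\subset\Gb^{V_\tau}$ consider all families $(y_{p,x})\in\Gb^{V\times X}$ such
that
\begin{itemize}
\item $y_{p,x}=y_{p',x'}$ whenever these vertices are identified in the construction of $\Sigma_\tau$;
\item the values at the vertices of $\Sigma_\tau$ form an element of $Z$;
\item $z_p=(y_{p,x})_{x\in X}\,\tau_p$ belongs to $\Delta$ for every $p\in V$.
\end{itemize}
Let $\Phi_\tau(Z)\subset\Gb^V$ be the set of the resulting families $(\lambda(z_p))_{p\in V}$. It is a homomorphic image of
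an intersection of cosets in the virtually nilpotent group $(\Gb\wr\Sym(X))^V$. Hence it is a coset, and it is computable
from $Z$ by (F4). We have
\begin{equation}\label{eqn_sound}
\Phi_\tau(\Sol(\Sigma_\tau))\subset\Sol(\Sigma).
\end{equation}
Indeed, lift the $y_{p,x}$ to elements $g_{p,x}\in G$ that agree at identified vertices and solve $\Sigma_\tau$. By
(\ref{eqn_membership}) the automorphisms $g_p=(g_{p,x})_x\,\tau_p$ belong to $G$ and $\bar g_p=\lambda(z_p)$. They solve
$\Sigma$.

\begin{proof}[Proof of Theorem~\ref{thm_conjugacy}]
Compute $S$, $\Gb$, $\Delta$ and $\lambda$ by Lemma~\ref{lemma_compute_K}, and compute $\mathcal F$. For
$\Sigma\in\mathcal F$ let $Z_0(\Sigma)$ be the smallest coset containing the images of all solutions that lie in the finite
set $S^V$. Let $Z_{n+1}(\Sigma)$ be the smallest coset containing
\[
Z_n(\Sigma)\ \cup\bigcup_{\tau\ \mathrm{admissible}}\Phi_\tau\bigl(Z_n(\Sigma_\tau)\bigr).
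\]
These cosets are computable, and $Z_n(\Sigma)\subset\Sol(\Sigma)$ by (\ref{eqn_sound}) and induction.

Conversely, we claim that $Z_n(\Sigma)$ contains the image of every solution $(g_p)$ whose states at level $n$ all lie in
$S$. For $n=0$ this is the definition. For $n>0$ put $\tau=(\pi_{g_p})$. The states $g_p|_x$ give a solution of
$\Sigma_\tau$ whose states at level $n-1$ lie in $S$. By induction and (\ref{eqn_membership}), the family $(\bar g_p)$
belongs to $\Phi_\tau(Z_{n-1}(\Sigma_\tau))$, which proves the claim. Since $G$ is contracting, every solution has this
property for some $n$. Therefore
\[
\Sol(\Sigma)=\bigcup_{n\geq0}Z_n(\Sigma).
\]

The groups $\Gb^V$ satisfy the ascending chain condition on subgroups, and hence on cosets. As $\mathcal F$ is finite,
there is $n$ with $Z_{n+1}(\Sigma)=Z_n(\Sigma)$ for all $\Sigma\in\mathcal F$. We can detect this by (F4). From this step
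on nothing changes, so $Z_n(\Sigma)=\Sol(\Sigma)$. The given system has a solution if and only if its coset $Z_n$ is
non-empty.
\end{proof}

When a conjugator exists, it can be found by enumerating $G$. The theorem also solves a membership problem.

\begin{corollary}
If $G$ is not virtually cyclic, then it is decidable whether a given bounded automorphism $f$ belongs to $G$.
\end{corollary}
\begin{proof}
An automorphism that centralizes $G$ preserves the support of every group $v*K$. So it fixes every vertex $v$ and is
trivial. Hence $f\in G$ if and only if some $g\in G$ satisfies $g^{-1}sg=f^{-1}sf$ for all $s\in S$.
\end{proof}

\section{Examples}

Let $X=\{0,1\}$, and let $\sigma$ be the transposition of $X$. The first example illustrates the algorithm and shows how
conjugacy in $G$ differs from conjugacy in $\Pol$.

\begin{example}
The Basilica group $G$ is generated by $a=(e,b)$ and $b=(e,a)\sigma$. It is weakly regular branch over $K=[G,G]$, and the
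exponent sums $\alpha,\beta$ of $a,b$ identify $\Gb=G/K$ with $\mathbb Z^2$ (see \cite{gz1}). The group $\Delta$ consists
of the elements $(y_0,y_1)\sigma^\varepsilon$, $\varepsilon\in\{0,1\}$, with $\alpha(y_1)-\alpha(y_0)=\varepsilon$. Every
$g\in G$ satisfies $\alpha(g)=\beta(g|_0)+\beta(g|_1)$.

By (\ref{eqn_membership}) the automorphisms $g=(b,b^{-1})$ and $h=(a^{-1}ba,b^{-1})$ belong to $G$. They are conjugate in
$\Pol$ by $(a,e)$. Suppose that they are conjugate by $f\in G$. If $\pi_f=\sigma$, then $f|_0$ conjugates $b$ to $b^{-1}$,
which is impossible in $\Gb$. So $f=(c_0a,c_1)$, where $c_0,c_1\in G$ commute with $b$. Every element that commutes with
$b$ has the form $(y,y)b^\varepsilon$, and the value of $\alpha$ on it is $2\beta(y)$. Hence
$\alpha(f|_1)-\alpha(f|_0)$ is odd, and the image of $f$ is not in $\Delta$. Thus $g$ and $h$ are not conjugate in $G$.
\end{example}

The second example concerns the hypotheses of Theorem~\ref{thm_structure}.

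\begin{example}
The adding machine $a=(e,a)\sigma$ is bounded and generates a self-replicating infinite cyclic group. Here all the groups
$N_v$ are trivial, so any two points of $X^\omega$ are linked. This is the exceptional case of the theorem.

The group $\langle a,\sigma\rangle\cong\mathbb Z\wr\Sym(X)$ is generated by a bounded automaton and is transitive on all
levels, but it is not self-replicating. The product of two adding machines acts over the alphabet $X\times X$ as a
self-replicating contracting group isomorphic to $\mathbb Z^2$, but its generators are not bounded. These two groups are
virtually abelian of rank $2$. So they are neither virtually cyclic nor weakly regular branch. Thus self-replication cannot
be weakened to transitivity on the levels, and boundedness cannot be weakened to contraction.
\end{example}

\end{document}
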